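\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Davie's type uniqueness with an exceptional set independent of the drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} Davie's theorem and its extensions say that, once an irregular drift $b$ is fixed, the equation $dX_t=b(X_t)dt+dL_t$ has a unique solution for almost every path of the noise $L$. We determine when the two quantifiers can be exchanged. Let $L$ be a $d$-dimensional Wiener process ($\alpha=2$), a non-degenerate $\alpha$-stable type L\'evy process, or a fractional Brownian motion with Hurst index $1/\alpha$. We prove that almost every path of $L$ gives uniqueness for all bounded $\beta$-H\"older drifts simultaneously if and only if $\beta\ge 1-(\alpha-d)^+/2$. For the Wiener process the critical exponent is thus $1/2$ on the line and $1$ in higher dimensions. For drifts which are also $\kappa$-H\"older in time the critical exponent is $1-\min\{\alpha\kappa,(\alpha-d)^+/2\}$. The uniqueness results apply to drifts which depend on the whole path of the noise in an arbitrary way.

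\section{Introduction}

Let $L=(L_t)$ be a $d$-dimensional process on $(\Omega,\F,P)$. For a fixed $\omega\in\Omega$ we consider the integral equation
\begin{equation}\label{eq}
X_t=x+\int_s^t b(r,X_r)\,dr+L_t(\omega)-L_s(\omega),\qquad t\in[s,1].
\end{equation}
Davie \cite{D} proved that if $L$ is a Wiener process and $b$ is bounded and Borel, then \eqref{eq} has exactly one solution for almost every $\omega$. Priola \cite{P} obtained such a theorem for a class of $\alpha$-stable type L\'evy processes and $\beta$-H\"older drifts with $\beta>1-\alpha/2$. His exceptional set does not depend on $s$ and $x$ (see also \cite{Sh}, \cite{CZZ}). For fractional Brownian motion with Hurst index $H=1/\alpha$ the same condition on $\beta$ was found by Catellier and Gubinelli \cite{CG}. For counterexamples below this exponent when $H\ge1/2$, see \cite{HR}.

These results are often summarized by saying that one path of the noise regularizes an ill-posed ODE. However, the exceptional set depends on $b$, so the path has to be chosen after the equation. This is a serious restriction, because in nonlinear problems the drift is itself a function of the noise (cf. \cite{F}, \cite{CG}). Some restriction is needed: as observed by Flandoli, Gubinelli and Priola \cite{FGP}, a drift of the form
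\begin{equation}\label{comoving}
b(t,x)=g(x-L_t(\omega))
\end{equation}
removes the noise from the equation. But this drift varies in time as fast as the noise does. The example leaves open whether a typical path regularizes all \emph{time-independent} drifts in a given H\"older class. We give a complete answer to this question.

Our assumption on the noise (Hypothesis \ref{hyp}) covers the Wiener process, stable type processes and fractional Brownian motion. Set
\begin{equation}\label{crit}
\sigma=\frac{(\alpha-d)^+}{2},\qquad \beta_*=1-\sigma .
\end{equation}
Let $C_b^\beta$ be the space of bounded $\beta$-H\"older vector fields on $\R^d$. For $\beta=0$ we mean the bounded Borel ones.

\begin{theorem}\label{main1}
Assume Hypothesis \ref{hyp} and let $\beta\in[0,1]$.

\noindent (a) If $\beta\ge\beta_*$, there is an event $\Omega'$ with $P(\Omega')=1$ such that \eqref{eq} has exactly one solution for every $\omega\in\Omega'$, every $b\in C^\beta_b$, every $s\in[0,1]$ and every $x\in\R^d$.

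\noindent (b) If $\beta<\beta_*$, then for almost every $\omega$ there is a continuous, compactly supported $b\in C_b^\beta$ for which \eqref{eq}, with $s=0$ and $x=0$, has more than one solution.
\end{theorem}

When $\alpha>d$ we have $\beta_*=1-\alpha/2+d/2$. Compared with the exponent of \cite{D}, \cite{P} and \cite{CG}, exchanging the quantifiers therefore costs exactly $d/2$ derivatives. Here are some special cases.
\begin{itemize}
\item Almost every path of a real Wiener process gives uniqueness for all $b\in C_b^{1/2}$, and $1/2$ cannot be lowered. In particular the exceptional set in Davie's theorem must depend on $b$, even for time-independent drifts on the line.
\item For a real symmetric $\alpha$-stable process with $\alpha>1$ the critical exponent is $(3-\alpha)/2$. If $\alpha\le1$, or if $d\ge2$, a typical stable or Wiener path regularizes no class $C_b^\beta$ with $\beta<1$.
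\item Almost every fractional Brownian path gives uniqueness for all bounded Borel drifts $b(x)$ if and only if $H\le 1/(d+2)$.
\end{itemize}

Our second result describes the transition between Theorem \ref{main1} and example \eqref{comoving}. For $\kappa\in(0,1]$ let $C^{\kappa,\beta}$ be the space of $\kappa$-H\"older maps from $[0,1]$ into $C_b^\beta$, and set $\beta_*(\kappa)=1-\min\{\alpha\kappa,\sigma\}$.

\begin{theorem}\label{main2}
Assume Hypothesis \ref{hyp} and let $\beta\in[0,1]$, $\kappa\in(0,1]$. With $C^{\kappa,\beta}$ in place of $C_b^\beta$, the conclusion of Theorem \ref{main1}(a) holds if $\beta>\beta_*(\kappa)$, and the conclusion of Theorem \ref{main1}(b) holds if $\beta<\beta_*(\kappa)$.
\end{theorem}

We do not decide the borderline case of Theorem \ref{main2}, and we do not consider distributional drifts.

The closest earlier work is \cite{CG}, where the first exceptional sets independent of the drift were obtained through the notion of $\rho$-irregularity. For fractional noise this method gives uniqueness when $\int|\hat b(\xi)|(1+|\xi|)^\gamma d\xi<\infty$ for some positive $\gamma>(3-\alpha)/2$. To contain the compactly supported $\beta$-H\"older functions, such a class requires $\beta>(3+d-\alpha)/2$. When $\alpha>d$ this is half a derivative above $\beta_*$, and for the Wiener process it does not go below the Lipschitz class. The approach was developed further, by means of averaging operators and local times, in \cite{GG1}, \cite{GG2}, \cite{HP} and, for L\'evy noise, in \cite{HL}. On the negative side, Davie \cite{D2} constructed \emph{diffusion} coefficients, depending on the Wiener path, for which a rough differential equation has several solutions. To our knowledge, neither half of Theorem \ref{main1} was known at the exponent $\beta_*$, even for the Wiener process.

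Let us describe the proofs. If $f$ is bounded and oscillates at frequency $\la$, then $\int f(L_t+u_t)dt$ has Gaussian tails at scale $\la^{-\alpha/2}$. This fact goes back to \cite{D}, and we prove it by the martingale method of \cite{CG}. A choice of $f$ depending on $\omega$ has about $\la^d$ degrees of freedom. A Lipschitz perturbation $u$, seen at precision $1/\la$, has only about $\la$ (the entropy of Lipschitz functions was used in this context in \cite{Sh}). So the supremum over $u$ costs nothing once we have paid for the supremum over $f$. As in \cite{CG} and \cite{GG1}, the difference of two solutions then solves a linear Young equation. At $\beta=\beta_*$ the contributions of the dyadic frequencies to this equation are not summable. We show that each of them has bounded variation up to a summable error, which is enough for an Osgood type argument.

For non-uniqueness we show that a time-independent drift can imitate \eqref{comoving}. We place a small oscillating profile $\varphi$ at each point of the trajectory, forming $\int\varphi(x-L_s)ds$. At the point $x=L_t+y$, the times $s$ close to $t$ produce a deterministic force depending on $y$, while the other times average out. The imitation costs $\sigma$ derivatives. A sequence of such forces pushes solutions away from $y=0$.

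Sections 3 and 4 contain the probabilistic estimates. Uniqueness is proved in Section 5 and non-uniqueness in Section 6.

\section{Notation and assumptions}

The space $(\Omega,\F,P)$ is complete. We write $\|\cdot\|_0$ for the supremum norm and $\|\cdot\|_\beta$ for the norm of $C_b^\beta$. We work on the time interval $[0,1]$; other intervals follow by scaling. The letters $C,c$ denote positive constants which may change from line to line. In almost sure statements they may depend on $\omega$.

\begin{hypothesis}\label{hyp}
One of the following holds.

\noindent (L) $L$ is a L\'evy process, $Ee^{i\xi\cdot L_t}=e^{-t\psi(\xi)}$, and for some $\alpha\in(0,2]$
\[
c|\xi|^\alpha\le \operatorname{Re}\psi(\xi)\le|\psi(\xi)|\le C|\xi|^\alpha,\qquad |\xi|\ge1 .
\]
(F) The components of $L$ are independent fractional Brownian motions with Hurst index $H\in(0,1)$, and $\alpha=1/H$.
\end{hypothesis}

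\begin{examples}
Condition (L) holds for all non-degenerate symmetric $\alpha$-stable processes, including those with independent components. It also holds for the symmetric truncated, tempered and relativistic stable processes considered in \cite[Section 6]{P}. It holds with $\alpha=2$ for every L\'evy process with a non-degenerate Gaussian part. No moment of $L_1$ is required.
\end{examples}

There is a filtration $(\F_t)$, to which $L$ is adapted, with the following property. For $s<t$, $L_t$ is the sum of an $\F_s$-measurable variable and a variable $\zeta_{s,t}$ independent of $\F_s$. In case (L), $\zeta_{s,t}=L_t-L_s$. In case (F), the Mandelbrot--Van Ness representation gives a centred Gaussian $\zeta_{s,t}$ with covariance $c(t-s)^{2H}I$.

Put $\Theta(r)=e^{-cr}$ in case (L) and $\Theta(r)=e^{-cr^{2H}}$ in case (F), with $c$ small. We use the following known facts.

\begin{lemma}\label{facts}
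Let $0\le s<t\le1$.

\noindent (i) $\|D^nEf(\cdot+\zeta_{s,t})\|_0\le C_n(t-s)^{-n/\alpha}\|f\|_0$ for bounded continuous $f$ and $n\ge1$.

\noindent (ii) The densities of $\zeta_{s,t}$ and of $\zeta_{s,t}$ modulo $2\pi\Z^d$ are bounded by $C(t-s)^{-d/\alpha}$.

\noindent (iii) $P(\sup_{s\le t'\le t}|L_{t'}-L_s|>r)\le C(t-s)r^{-\alpha}$ for $0<r\le1$.

\noindent (iv) For $0\le t_0<t_1<t_2<t_3\le1$ and $\xi^1,\xi^2,\xi^3\in\R^d$,
\[
\Big|E\exp\Big(i\sum_{l=1}^3\xi^l\cdot(L_{t_l}-L_{t_{l-1}})\Big)\Big|\le C\prod_{l=1}^3\Theta\big(|\xi^l|^\alpha(t_l-t_{l-1})\big).
\]
\end{lemma}

\begin{proof}
In case (F), and in case (L) with $\alpha=2$, the variable $\zeta_{s,t}$ has a non-degenerate Gaussian component, and (i) is the usual heat kernel bound. In case (L) with $\alpha<2$, assertion (i) for $n=1$ follows from \cite[Theorem 1.3]{SSW} (see \cite[Theorem 6.1]{P}). The semigroup property then gives all $n$.

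Assertion (ii) follows by Fourier inversion. In case (L), (iii) follows from $P(\sup_{t'\le t}|L_{t'}|>r)\le Ct\sup_{|\xi|\le1/r}|\psi(\xi)|$ (see \cite[Chapter 5]{BSW}), and (iv) from the independence of increments. In case (F), (iii) follows by scaling, and (iv) is local nondeterminism (see \cite{Pi}).
\end{proof}

Fix an integer $R\ge1$, on which constants may depend. Let $\U$ be the set of functions $u:[0,1]\to\R^d$ with $|u_0|\le R$ and Lipschitz constant at most $R$. For $j\ge1$ let $E_j$ be the space of real trigonometric polynomials whose frequencies $\xi\in R^{-1}\Z^d$ satisfy $2^{j-1}\le|\xi|\le2^{j+1}$. This space is invariant under translation and differentiation, and $\dim E_j\le C2^{jd}$. Bernstein's inequalities state that
\[
\|\partial^\gamma f\|_0\le2^{(j+1)|\gamma|}\|f\|_0,\qquad \|f\|_0\le C_n2^{-jn}\|D^nf\|_0,\qquad f\in E_j .
\]
Since $Ef(\cdot+\zeta_{s,t})\in E_j$, Lemma \ref{facts}(i) gives, for every $n$,
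\begin{equation}\label{decay}
|E[f(L_t)\,|\,\F_s]|\le C_n\big(1+2^{j\alpha}(t-s)\big)^{-n}\|f\|_0,\qquad f\in E_j .
\end{equation}

A $2\pi R$-periodic $b\in C_b^\beta$ has a Littlewood--Paley decomposition $b=\sum_{j\ge0}b_j$ (see \cite[Chapter 2]{BCD}). The blocks $b_j$ depend linearly on $b$, their components belong to $E_j$ for $j\ge1$, and
\begin{equation}\label{LP}
\|b_j\|_0+2^{-j}\|Db_j\|_0\le C2^{-j\beta}\|b\|_\beta,\qquad j\ge0 .
\end{equation}
The partial sums are bounded by $C\|b\|_0$ and converge to $b$ almost everywhere.

Finally, $\D_m$ is the family of the $2^m$ dyadic subintervals of $[0,1]$ of length $2^{-m}$. For a function $G$ and an interval $J$, we write $G(J)$ for the increment of $G$ over $J$. The $q$-variation of $G$ on $J$ is $[G]_{q,J}=\sup(\sum_i|G(J_i)|^q)^{1/q}$, the supremum being over partitions of $J$. We omit $J$ when $J=[0,1]$.

\section{Preliminary estimates on averages along the noise}

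In this section $F:[0,1]\to E_j$ is a deterministic bounded Borel map, and
\[
\|F\|=\Big(\int_0^1\|F_t\|_0^2\,dt\Big)^{1/2}.
\]

\begin{lemma}\label{azuma}
There is $C$ such that, for all $j$, $F$ and $K\ge1$,
\[
P\Big(\Big|\int_0^1F_t(L_t)dt\Big|>C2^{-j\alpha/2}\sqrt K\,\|F\|\Big)\le2e^{-K}.
\]
\end{lemma}

\begin{proof}
Divide $[0,1]$ into $M=\lceil2^{j\alpha}\rceil$ equal intervals $J_1,\dots,J_M$. Put $Y_l=\int_{J_l}F_t(L_t)dt$, $a_l=\int_{J_l}\|F_t\|_0dt$ and $Y_0=a_0=0$. By \eqref{decay},
\[
|E[Y_l\,|\,\F_{i/M}]|\le Ca_l(1+l-i)^{-2},\qquad 0\le i\le l .
\]
Consider the martingale $i\mapsto E[\sum_lY_l\,|\,\F_{i/M}]$. Its initial value is bounded by $c_0$ and its $i$-th increment by $c_i$, where $c_i=C\sum_{l\ge i}a_l(1+l-i)^{-2}$. By the convolution inequality and Cauchy--Schwarz,
\[
\sum_ic_i^2\le C\sum_la_l^2\le C2^{-j\alpha}\|F\|^2 .
\]
The assertion follows from the Azuma--Hoeffding inequality.
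\end{proof}

\begin{lemma}\label{chain}
Suppose that $F$ vanishes outside an interval $J$, and let $K\ge j+2^j|J|$. Put $\Lambda(u)=\int_0^1F_t(L_t+u_t)dt$. Outside an event of probability at most $Ce^{-K}$ we have, for all $u,v\in\U$,
\begin{align*}
|\Lambda(u)|&\le C2^{-j\alpha/2}\sqrt K\,\|F\|,\\
|\Lambda(u)-\Lambda(v)|&\le C2^{-j\alpha/2}\sqrt K\,\|F\|\,(2^j\|u-v\|_0)^{1/2}.
\end{align*}
The constant $C$ is deterministic and does not depend on $j,F,J,K$.
\end{lemma}

\begin{proof}
For $i\ge j$ there is a set $\U_i\subset\U$ which is $2^{-i}$-dense for the supremum norm on $J$ and satisfies
\[
\log\#\U_i\le C(i+2^i|J|)\le C2^{i-j}K .
\]
To see this, round the values of $u$ to precision $c2^{-i}$ on a time grid of mesh $c2^{-i}$. There are at most $C2^{id}$ choices for the first value and at most $C$ for each later one.

Call $(u',u'')$ a link of level $i$ if $u',u''\in\U_i\cup\U_{i+1}$ and $|u'-u''|\le3\cdot2^{-i}$ on $J$. For such a pair the map $t\mapsto F_t(\cdot+u'_t)-F_t(\cdot+u''_t)$ takes values in $E_j$ and has norm at most $C2^{j-i}\|F\|$. Apply Lemma \ref{azuma} to each link, with $C'2^{i-j}K$ in place of $K$ and $C'$ large. Apply it also to $F_t(\cdot+u'_t)$ for $u'\in\U_j$, with $C'K$ in place of $K$. Outside an event of probability $Ce^{-K}$, the first assertion then holds on $\U_j$, and
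\[
|\Lambda(u')-\Lambda(u'')|\le C2^{-j\alpha/2}\sqrt K\,\|F\|\,2^{(j-i)/2}
\]
for all links of all levels $i\ge j$.

Approximate $u\in\U$ by $u^i\in\U_i$. Since $\Lambda$ is continuous, summing over the links $(u^i,u^{i+1})$ proves the first assertion. This also gives the second one if $\|u-v\|_0>2^{-j}$. Otherwise, for $u\ne v$, take $i_0\ge j$ with $2^{-i_0-1}<\|u-v\|_0\le2^{-i_0}$. Then $(u^{i_0},v^{i_0})$ is a link, and it suffices to sum over the levels $i\ge i_0$.
\end{proof}

\section{Estimates which are uniform in the drift}

In this section $\alpha>d$, so that $\sigma=(\alpha-d)/2>0$.

\begin{proposition}\label{unif}
Almost surely there is $C$ such that, for all $j\ge1$, $m\ge0$, $f\in E_j$ with $\|f\|_0\le1$, and $u,v\in\U$,
\begin{gather}
\sum_{J\in\D_m}\Big|\int_Jf(L_t+u_t)dt\Big|^2\le C2^{-j\alpha}(1+2^{jd-m}),\label{u1}\\
\sum_{J\in\D_m}\Big|\int_J[f(L_t+u_t)-f(L_t+v_t)]dt\Big|^2\le C2^{-j\alpha}(1+2^{jd-m})\,2^j\|u-v\|_0.\label{u2}
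\end{gather}
\end{proposition}

\begin{proof}
The left side of \eqref{u1} is at most the squared norm of the bilinear form
\[
(f,a)\mapsto\sum_{J\in\D_m}a_J\int_Jf(L_t+u_t)dt
\]
on $(E_j,\|\cdot\|_0)\times\ell^2(\D_m)$. Choose $1/4$-nets in the two unit balls. The norm of any bilinear form is at most twice its largest absolute value on the product of the nets. This product has at most $\exp(C(2^{jd}+2^m))$ elements.

For each such element $(f,a)$ put $F_t=a_Jf$ for $t\in J$, so that $\|F\|\le2^{-m/2}$. Apply Lemma \ref{chain} on $[0,1]$ with $K=C'(2^{jd}+2^m)$ and $C'$ large. We obtain \eqref{u1}, and in the same way \eqref{u2}, outside an event of probability $C\exp(-2^{jd}-2^m)$. By the Borel--Cantelli lemma only finitely many pairs $(j,m)$ are exceptional. These are covered by enlarging $C$.
\end{proof}

\begin{remark}\label{ac}
Let $\nu$ be the occupation measure of $L+u$ on the torus $\R^d/2\pi R\Z^d$. By duality, \eqref{u1} with $m=0$ shows that the $j$-th Littlewood--Paley block of $\nu$ has $L^1$ norm at most $C2^{-j\sigma}$. So $\nu$ is absolutely continuous. Hence, on the event of Proposition \ref{unif}, every path $L+u$ with $u\in\U$ spends zero time in every Lebesgue null set.
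\end{remark}

The next deterministic consequence of \eqref{u1} is what allows us to reach the critical exponent. Define $q\in(1,2)$ by $\frac1q=\frac12+\frac1{4(2\sigma+1)}$.

\begin{lemma}\label{dec}
On the event of Proposition \ref{unif}, let $f\in E_j$, $\|f\|_0\le1$, $u\in\U$, and
\[
G(t)=2^{j\sigma}\int_0^tf(L_r+u_r)dr .
\]
Let $G^m$ be the piecewise affine interpolation of $G$ on $\D_m$. Then, for every interval $J$,
\[
[G^j]_{1,J}\le C|J|^{1/2},\qquad [G-G^j]_q\le C2^{-j/4}.
\]
\end{lemma}

\begin{proof}
By \eqref{u1} and the trivial bound $|G(J)|\le2^{j\sigma}|J|$,
\[
\sum_{J\in\D_m}|G(J)|^2\le C\min\{2^{-j},2^{2j\sigma-m}\},\qquad m\ge j .
\]
For $m=j$ this bounds the derivative of $G^j$ in $L^2(0,1)$, which gives the first estimate.

The function $G^m-G^{m-1}$ is a sum of tents based on the intervals of $\D_{m-1}$. The height of each tent is at most the larger of the values $|G(J)|$ on the two halves of its base. Thus, for $m>j$,
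\[
[G^m-G^{m-1}]_q\le C\Big(\sum_{J\in\D_m}|G(J)|^q\Big)^{1/q}\le C2^{m(\frac1q-\frac12)}\min\{2^{-j/2},2^{j\sigma-m/2}\}.
\]
The right side grows geometrically up to $m=j(2\sigma+1)$, where it equals $C2^{-j/4}$, and then decays geometrically. Summing over $m>j$ completes the proof.
\end{proof}

For time-dependent drifts we need a better bound on short intervals. During a short time the path sees only a small part of $f$, so fewer degrees of freedom matter.

\begin{proposition}\label{loc}
Let $\eta>0$. Almost surely there is $C$ such that, for all $\la=2^j$, all $f\in E_j$ with $\|f\|_0\le1$, all $u\in\U$ and all dyadic intervals $J$,
\[
\Big|\int_Jf(L_t+u_t)dt\Big|\le C\la^\eta|J|\,\big(1+\la|J|^{1/\alpha}\big)^{-\sigma}.
\]
\end{proposition}

\begin{proof}
The estimate is trivial if $|J|\le\la^{-\alpha}$. There are at most $2\la^\alpha$ other dyadic intervals. For each of them put $r=\min\{1,\la^{\eta/d}|J|^{1/\alpha}\}$. Then $r\ge1/\la$, and $r\ge|J|$ because $\alpha>1$. Fix a covering of the torus by balls of radius $r$ whose centres are $r$-separated.

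We claim that there is $n$ with the following property. Almost surely, for large $j$, all these $J$ and all $u\in\U$, the image of $(L+u)(J)$ in the torus lies in a union $U$ of at most $n$ of the balls.

This is clear if $r=1$, so let $r<1$. In case (L), apply Lemma \ref{facts}(iii) and the strong Markov property at the successive times when $L$ has moved by more than $r$. The probability that $L(J)$ cannot be covered by $n'$ closed balls of radius $r$ is at most $(C\la^{-\alpha\eta/d})^{n'}$. For large $n'$ this is summable over $J$ and $j$. In case (F) one ball suffices, by the Gaussian tail of the supremum. Since $u$ varies by at most $Rr$ on $J$, the claim follows.

The number of pairs $(J,U)$ is bounded by a power of $\la$. By Bernstein's inequality, on a cube of side $1/\la$ the function $f$ is within $\la^{-\alpha}/4$ of its Taylor polynomial of degree $Cj$. Rounding the coefficients, we find a subset $\mathcal N$ of the unit ball of $E_j$ which is $\la^{-\alpha}$-dense for the supremum norm on $U$ and satisfies $\log\#\mathcal N\le C(\la r)^dj^{d+1}$.

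Apply Lemma \ref{chain} to $F=1_Jf'$, $f'\in\mathcal N$, with $K=C'(\la r)^dj^{d+1}$ and $C'$ large. The Borel--Cantelli lemma gives, for large $j$,
\[
\Big|\int_Jf(L_t+u_t)dt\Big|\le C\la^{-\alpha/2}|J|^{1/2}(\la r)^{d/2}j^{(d+1)/2}+\la^{-\alpha}|J|.
\]
The right side is at most $C\la^\eta|J|(\la|J|^{1/\alpha})^{-\sigma}$.
\end{proof}

\section{Uniqueness for all drifts on one event}

The rest of the uniqueness proof is deterministic. We use Young's inequality (see \cite[Chapter 6]{FV}). If $1\le q<2$ and $A$, $z$ are Lipschitz on $J=[s,t]$, with matrix and vector values respectively, then
\[
\Big[\int_s^\cdot dA_r\,z_r\Big]_{q,J}\le C_q[A]_{q,J}\big(|z_s|+[z]_{q,J}\big).
\]

\begin{lemma}\label{young}
Let $A',A'',h,z$ be Lipschitz on an interval $J$ with left endpoint $s$. Suppose that $z_t=z_s+\int_s^td(A'+A'')_r\,z_r+h_t-h_s$ on $J$. Then, with $C$ depending only on $q\in[1,2)$,
\[
\sup_J|z|\le C\exp\big(C[A']_{1,J}+C[A'']_{q,J}^q\big)\,\big(|z_s|+[h]_{q,J}\big).
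\]
\end{lemma}

\begin{proof}
The quantity $V(J)=[A']_{1,J}+[A'']^q_{q,J}$ is continuous and superadditive in $J$. So $J$ splits into at most $1+CV(J)$ intervals $J'$ on which $[A'+A'']_{q,J'}\le1/(2C_q)$. If $s'$ is the left endpoint of $J'$, Young's inequality gives $[z]_{q,J'}\le|z_{s'}|+2[h]_{q,J}$. Hence $\sup_{J'}|z|\le2|z_{s'}|+2[h]_{q,J}$, and we iterate this bound.
\end{proof}

The following theorem contains the positive parts of Theorems \ref{main1} and \ref{main2}.

\begin{theorem}\label{pos}
Assume Hypothesis \ref{hyp}. There is an event $\Omega'$ of probability one with the following property. Let $\omega\in\Omega'$. Let either $b\in C_b^\beta$ with $\beta\ge\beta_*$, or $b\in C^{\kappa,\beta}$ with $\beta>\beta_*(\kappa)$. Then:

\noindent (i) For all $s$ and $x$, equation \eqref{eq} has a solution $\phi(s,\cdot,x)$. Every solution on an interval $[s,\tau]$ coincides with it.

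\noindent (ii) $\phi(s,t,x)=\phi(r,t,\phi(s,r,x))$ for $s\le r\le t$.

\noindent (iii) For every $M$ there are $C,\gamma>0$, depending on $\omega$, $b$ and $M$, such that
\[
\sup_{0\le s\le t\le1}|\phi(s,t,x)-\phi(s,t,x')|\le C|x-x'|^\gamma,\qquad |x|,|x'|\le M .
\]
If $\beta>\beta_*$ one can take $\gamma=1$.
\end{theorem}

\begin{proof}
The case $\beta=1$ is classical. So we assume $\beta<1$, which forces $\alpha>d$. Let $\Omega'$ be the event on which $L$ is c\`adl\`ag and Propositions \ref{unif} and \ref{loc} hold for all integers $R$ and all rational $\eta>0$. Fix $\omega\in\Omega'$, $b$ and $M$.

All solutions with $|x|\le M$ stay in the ball of radius $M+\|b\|_0+2\|L(\omega)\|_0$. We cut $b$ off outside this ball and extend it periodically, without increasing $\|b\|_0$. Thus we may assume that $b$ is $2\pi R$-periodic. For $R$ large and any such solution $X$, the function $u=X-L$, extended by constants to $[0,1]$, belongs to $\U$. For $u\in\U$ set
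\[
A_j^u(t)=\int_0^tDb_j(r,L_r+u_r)dr,\qquad h_j^u(t)=\int_0^tb_j(r,L_r+u_r)dr .
\]
The map $t\mapsto b(t,\cdot)$ is continuous for the supremum norm. Hence $\sum_jb_j(t,x)=b(t,x)$ for all $t$ and all $x$ outside one Lebesgue null set. By Remark \ref{ac} and dominated convergence,
\begin{equation}\label{sum}
\int_0^tb(r,L_r+u_r)dr=\sum_{j\ge0}h_j^u(t).
\end{equation}

\noindent\emph{Step I.} We show that, for some $q<2$ and $\eps\ge0$,
\begin{equation}\label{blocks}
[A_j^u]_q+2^j[h_j^u]_q\le C2^{-j\eps},\qquad j\ge0,\ u\in\U,
\end{equation}
with $\eps>0$ if $\beta>\beta_*$. The case $j=0$ is trivial. For time-independent $b$, \eqref{blocks} follows from \eqref{LP} and Lemma \ref{dec}, with $\eps=\beta-\beta_*$.

For $b\in C^{\kappa,\beta}$ choose $\sigma'$ with $1-\beta<\sigma'<\min\{\sigma,\alpha\kappa\}$. Choose a rational $\eta>0$ with $\eps:=\beta+\sigma'-1-\eta>0$. Let $F$ be a component of $Db_j$ or of $2^jb_j$. As a map from $[0,1]$ into $E_j$, it has $\kappa$-H\"older norm at most $C2^{j(1-\beta)}$.

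Let $J\in\D_m$. For $i\ge m$ approximate $F$ by freezing time at the left endpoints of the intervals of $\D_i$. We apply Proposition \ref{loc} to the first approximation, and to the differences of consecutive ones on each of their intervals of constancy. This gives
\begin{align*}
\Big|\int_JF_t(L_t+u_t)dt\Big|&\le C2^{-j\eps}|J|\Big(2^{m\sigma'/\alpha}+\sum_{i>m}2^{-i\kappa}2^{i\sigma'/\alpha}\Big)\\
&\le C2^{-j\eps}|J|^{1-\sigma'/\alpha}.
\end{align*}
By dyadic decomposition the bound extends to all intervals $J$. Since $1-\sigma'/\alpha>1/2$, we get \eqref{blocks} with $1/q=1-\sigma'/\alpha$.

\smallskip\noindent\emph{Step II.} We prove existence. By \eqref{blocks} the series \eqref{sum} converges uniformly in $t$ and $u\in\U$. So its sum depends continuously on $u$. Consider the compact convex set of $\|b\|_0$-Lipschitz functions on $[s,1]$ with $u_s=x-L_s$. The map $u\mapsto x-L_s+\int_s^\cdot b(r,L_r+u_r)dr$ sends this set into itself, and it has a fixed point by Schauder's theorem.

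\smallskip\noindent\emph{Step III.} We compare two solutions $L+u$ and $L+v$ on an interval $J$ with left endpoint $s$. Let $z=u-v$ and $m\ge0$. By \eqref{sum} we have $z_t=z_s+\int_s^tdA_r\,z_r+h_t-h_s$ on $J$, where
\[
A=\sum_{j\le m}\int_0^1A_j^{\tau u+(1-\tau)v}\,d\tau,\qquad h=\sum_{j>m}(h_j^u-h_j^v).
\]
The set $\U$ is convex, so \eqref{blocks} applies to all these terms. In particular $[h]_q\le C2^{-m}$.

If $\beta>\beta_*$, then $[A]_q\le C$ uniformly in $m$. We apply Lemma \ref{young} with $A'=0$ and let $m\to\infty$. The result is $\sup_J|z|\le C|z_s|$.

If $\beta=\beta_*$, then $b$ is time-independent and $\|Db_j\|_0\le C2^{j\sigma}$. We split each term of $A$ with $j\ge1$ as in Lemma \ref{dec}, and put the term $j=0$ in the first part. This gives $A=A'+A''$ with
\[
[A']_{1,J}\le C(m+1)|J|^{1/2},\qquad [A'']_q\le C\sum_{j\ge1}2^{-j/4}\le C .
\]
By Lemma \ref{young} there is $\ell>0$, independent of $m$, $s$, $u$ and $v$, such that
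\[
\sup_J|z|\le C2^{m/2}\big(|z_s|+2^{-m}\big)\qquad\text{if }|J|\le\ell .
\]
Optimizing in $m$ gives $\sup_J|z|\le C(|z_s|^{1/2}+|z_s|)$. We iterate this over at most $\lceil1/\ell\rceil$ intervals.

In both cases we obtain uniqueness and (iii). Assertion (ii) follows from uniqueness.
\end{proof}

\begin{remark}
Since $\Omega'$ does not depend on $b$, Theorem \ref{pos} applies to random drifts $b(t,x,\omega)$, with no adaptedness or regularity in $\omega$. By a cut-off argument, uniqueness of c\`adl\`ag solutions holds on $\Omega'$ also for unbounded drifts which have the required regularity only locally in $x$.
\end{remark}

\section{Non-uniqueness below the critical exponent}

Now $\alpha$ and $d$ are arbitrary, $\sigma$ is given by \eqref{crit}, and $R=1$. Our drifts will be parallel to the first basis vector $e_1$.

\subsection{A drift which follows the path}

Fix an even, non-zero function $\rho\ge0$ in $C_0^\infty(\R^d)$, supported in $\{1/2\le|\xi|\le2\}$. For $\la=2^j$ define $\varphi_\la\in E_j$ by
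\[
\varphi_\la(x)=\la^{-d}\sum_{\xi\in\Z^d}\rho(\xi/\la)\,\frac{\xi_1}\la\,\sin(\xi\cdot x).
\]
By the Poisson summation formula, for every $n$,
\begin{equation}\label{kernel}
|\varphi_\la(x)|+\la^{-1}|D\varphi_\la(x)|\le C_n\big(1+\la\operatorname{dist}(x,2\pi\Z^d)\big)^{-n}.
\end{equation}
Fix $\eta\in(0,\alpha)$ and, for each $j$, a deterministic interval $I\subset[0,1]$. Set
\begin{equation}\label{B}
B(t,x)=\la^\alpha\int_I\chi_\la(t-s)\,\varphi_\la(x-L_s)\,ds .
\end{equation}
We consider two choices of the weight $\chi_\la$.
\begin{itemize}
\item[(A)] $\chi_\la\equiv1$. Then $B$ does not depend on time.
\item[(T)] $\chi_\la(r)=\chi(\la^{\alpha-\eta}r)$, where $\chi\in C_0^\infty(\R)$, $0\le\chi\le1$ and $\chi=1$ near $0$.
\end{itemize}

\begin{lemma}\label{size}
Almost surely the following holds for all large $j$. In case (A), $\|B\|_0\le\la^{\sigma+\eta}$. In case (T), $\|B\|_0\le C\la^\eta$ and $\|\partial_tB\|_0\le C\la^\alpha$. In both cases, for all $u,v\in\U$ and $s<t$,
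\begin{gather}
\Big|\int_s^tB(r,L_r+u_r)dr\Big|\le C\la^\eta\big((t-s)^{1/2}+\la^{-1/4}\big),\label{b1}\\
\Big|\int_s^t[B(r,L_r+u_r)-B(r,L_r+v_r)]dr\Big|\le C\la^\eta\big((\la\|u-v\|_0)^{1/2}+\la^{-1/4}\big).\label{b2}
\end{gather}
\end{lemma}

\begin{proof}
The bounds on $B$ and $\partial_tB$ in case (T) are immediate from \eqref{B}.

In case (A) fix $x$. Divide $[0,1]$ into intervals $J_l=[(l-1)h,lh]$ with $1/h=\lceil\la^{\alpha-\eta}\rceil$, and put $Y_l=\int_{J_l\cap I}\varphi_\la(x-L_s)ds$. By \eqref{decay}, $E[Y_l|\F_{(l-2)h}]=O(\la^{-n})$ for $l\ge2$ and every $n$. We subtract these conditional means and apply Burkholder's inequality to even and odd $l$ separately. For $p\ge2$ this gives
\[
\Big\|\sum_lY_l\Big\|_{L^p}\le C_p\Big\|\Big(\sum_lY_l^2\Big)^{1/2}\Big\|_{L^p}+O(\la^{-n}).
\]
Moreover $\sum_lY_l^2\le Ch\int_0^1|\varphi_\la(x-L_s)|ds$. By \eqref{kernel} and Lemma \ref{facts}(ii), for every $s$,
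\[
E\Big[\int_s^1|\varphi_\la(x-L_t)|dt\,\Big|\,\F_s\Big]\le C\int_0^1\min\{1,\la^{-d}t^{-d/\alpha}\}dt\le Cj\la^{-(\alpha\wedge d)} .
\]
By successive conditioning (Khasminskii's lemma), the $L^p$ norm of $\int_0^1|\varphi_\la(x-L_s)|ds$ is at most $C_pj\la^{-(\alpha\wedge d)}$. Since $\sigma=(\alpha-\alpha\wedge d)/2$, we obtain $\|B(x)\|_{L^p}\le C_pj^{1/2}\la^{\sigma+\eta/2}$ for every $p$.

The function $B$ is periodic and $\|DB\|_0\le C\la^{\alpha+1}$. So it suffices to bound it on a grid of mesh $\la^{-\alpha-2}$. Markov's inequality with large $p$ and the Borel--Cantelli lemma give $\|B\|_0\le\la^{\sigma+\eta}$ for large $j$.

In case (T), and in case (A) with $\sigma=0$, estimates \eqref{b1} and \eqref{b2} follow from $\|B\|_0+\la^{-1}\|DB\|_0\le C\la^\eta$. In case (A) with $\sigma>0$ we use Section 4, whose estimates hold for all elements of $E_j$ and hence for $B$. Lemma \ref{dec} gives \eqref{b1}. If $s,t\in2^{-j}\Z$, then \eqref{b2} follows from \eqref{u2} with $m=j$ and Cauchy--Schwarz. For general $s,t$ the two end pieces are bounded by \eqref{b1}.
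\end{proof}

We next compute the force which $B$ exerts near the path. Let
\[
\mu(\xi)=2\operatorname{Re}\int_0^\infty Ee^{i\xi\cdot L_r}dr,\qquad|\xi|\ge1 .
\]
This equals $2\operatorname{Re}\psi(\xi)/|\psi(\xi)|^2$ in case (L) and $c|\xi|^{-\alpha}$ in case (F). So it is comparable with $|\xi|^{-\alpha}$. Define
\[
g_\la(z)=\la^{\alpha-d}\sum_{\xi\in\Z^d}\rho(\xi/\la)\,\mu(\xi)\,\frac{\xi_1}\la\,\sin\frac{z\xi_1}\la,\qquad z\in\R .
\]
This function is odd. We have $a\sin(za)\ge ca^2z$ for $|a|\le2$ and $z\in[0,1]$. Hence, for large $\la$,
\begin{equation}\label{g}
\|g_\la\|_0+\|g_\la'\|_0\le C,\qquad g_\la(z)\ge cz\quad\text{for }z\in[0,1].
\end{equation}
For an interval $J\subset[0,1]$ and a real Borel function $y$ on $J$ put
\[
\mathcal E(J,y)=\int_JB(t,L_t+y_te_1)dt-\int_{J\cap I}g_\la(\la y_t)dt .
\]

\begin{lemma}\label{var}
There is $\theta\in(0,1/10]$, independent of $\eta$, such that $E|\mathcal E(J,y)|^2\le C\la^{-10\theta}$ for all deterministic $I$, $J$ and $y$.
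\end{lemma}

\begin{proof}
\emph{Step I. The mean.} The increments of $L$ are stationary, and $|Ee^{i\xi\cdot L_r}|\le\Theta(\la^\alpha r)$ for $r\ge0$ and $\la/2\le|\xi|\le2\la$. Therefore
\[
\int_0^1\Big|\int_IEe^{i\xi\cdot(L_t-L_s)}ds-1_I(t)\mu(\xi)\Big|dt\le C\int_0^\infty r\,\Theta(\la^\alpha r)dr\le C\la^{-2\alpha}.
\]
In case (T), inserting $\chi_\la(t-s)$ changes the inner integral by $O(\la^{-n})$ for every $n$. Summing over $\xi$ we get $|E\mathcal E(J,y)|\le C\la^{-\alpha}$.

\smallskip\noindent\emph{Step II. The variance.} The variance of $\mathcal E(J,y)$ is at most
\begin{equation}\label{cov}
C\la^{2\alpha-2d}\sum_{\xi,\xi'}\int_{[0,1]^4}\big|Ee^{i(U+U')}-Ee^{iU}Ee^{iU'}\big|\,ds\,dt\,ds'dt',
\end{equation}
where $U=\xi\cdot(L_t-L_s)$ and $U'=\xi'\cdot(L_{t'}-L_{s'})$. The sum is over lattice points with $\la/2\le|\xi|,|\xi'|\le2\la$. By symmetry we may assume $s<t$ and $s'<t'$. Put $a=t-s$ and $a'=t'-s'$.

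Suppose first that $[s,t]$ and $[s',t']$ overlap. The product $|Ee^{iU}Ee^{iU'}|$ is at most $\Theta(\la^\alpha a)\Theta(\la^\alpha a')$, and $|s-s'|\le a+a'$. So its integral over this region is at most $C\la^{-3\alpha}$.

To bound $Ee^{i(U+U')}$, order the four times. The two outer gaps carry frequency $\xi$ or $\xi'$, and the middle gap carries $\xi+\xi'$. By Lemma \ref{facts}(iv), the integral of $|Ee^{i(U+U')}|$ is at most $C\la^{-2\alpha}(1+|\xi+\xi'|)^{-\alpha}$. Thus overlapping intervals contribute to \eqref{cov} at most
\[
C\la^{-\alpha}+C\la^{-d}\sum_{\xi\in\Z^d,\ |\xi|\le4\la}(1+|\xi|)^{-\alpha}\le C\la^{-(\alpha\wedge d)/2}.
\]

Now suppose that the intervals are at distance $\delta>0$. In case (L) the integrand vanishes. In case (F) both of its terms are at most $C\Theta(\la^\alpha a)\Theta(\la^\alpha a')$, by Lemma \ref{facts}(iv). So the region $\delta\le\la^{-\alpha/2}$ contributes at most $C\la^{-\alpha/2}$. If $\delta>\la^{-\alpha/2}$, then
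\[
|E[UU']|\le C\la^2aa'\delta^{2H-2}\le C\la^{1+\alpha}aa'.
\]
Since $(U,U')$ is centred Gaussian, the integrand is at most $|E[UU']|$ times the larger of its two terms. This region therefore contributes at most $C\la^{2\alpha}\la^{1+\alpha}\la^{-4\alpha}=C\la^{1-\alpha}$. As $\alpha>1$ in case (F), the proof is complete.
\end{proof}

We now allow $y$ to depend on $\omega$, provided it is small and varies slowly.

\begin{proposition}\label{sim}
Let $\eta\le\theta/100$. Almost surely the following holds for all large $j$. Let $y:[0,1]\to\R$ be $1$-Lipschitz, with
\begin{equation}\label{slow}
\|y\|_0\le\la^{\theta-1},\qquad|y_t-y_s|\le\la^{-1-\theta/4}\quad\text{whenever }|t-s|\le\la^{-\theta}.
\end{equation}
Then $|\mathcal E(J,y)|\le\la^{-\theta/10}$ for every interval $J$.
\end{proposition}

\begin{proof}
Take $n=2^m\in[\la^\theta,2\la^\theta)$. Consider the pairs $(J,\bar y)$ in which $J\in\D_m$ and $\bar y$ is affine on $J$, with endpoint values in $(\la n)^{-1}\Z\cap[-n/\la,n/\la]$. There are at most $Cn^5$ such pairs. By Lemma \ref{var}, the probability that $|\mathcal E(J,\bar y)|>n^{-2}$ for one of them is at most $Cn^9\la^{-10\theta}\le C\la^{-\theta}$. So almost surely this does not happen for large $j$.

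Given $y$, round its values at the points $i/n$ to the above grid, and let $\bar y$ be the piecewise affine interpolation. Then $\|y-\bar y\|_0\le C\la^{-1-\theta/4}$, and $ye_1,\bar ye_1\in\U$ for large $j$. An arbitrary interval $J$ consists of at most $n$ intervals of $\D_m$ and two end pieces. Using \eqref{b1} and \eqref{g} for the end pieces, we get
\[
|\mathcal E(J,\bar y)|\le n^{-1}+C\la^{\eta-\theta/2}.
\]
By \eqref{b2} and \eqref{g}, $|\mathcal E(J,y)-\mathcal E(J,\bar y)|\le C\la^{\eta-\theta/8}$. Both bounds are $o(\la^{-\theta/10})$.
\end{proof}

\subsection{Construction of the counterexamples}

The next theorem completes the proofs of Theorems \ref{main1} and \ref{main2}. Indeed, $\beta<\beta_*(\kappa)$ means that $\beta<1-\sigma$ or $\beta<1-\alpha\kappa$.

\begin{theorem}\label{neg}
Assume Hypothesis \ref{hyp}. If $0\le\beta<1-\sigma$, then almost surely there is a continuous, compactly supported $b\in C_b^\beta$ for which \eqref{eq}, with $s=0$ and $x=0$, has two different solutions. If $0\le\beta<1-\alpha\kappa$, the same holds with $b\in C^{\kappa,\beta}$.
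\end{theorem}

\begin{proof}
For the first assertion we use case (A) and put $\bar\sigma=\sigma$. For the second we use case (T) and put $\bar\sigma=\alpha\kappa$. Let $\eps=\theta/40$, and choose an integer $N$ with
\[
N\ge16/\eps,\qquad N\ge4/\alpha,\qquad\beta+\bar\sigma+4/N<1 .
\]
Put $\eta=1/N$. For $l\ge1$ let $B_l$ be the field \eqref{B} with
\[
\la=\la_l=2^{Nl},\qquad I=I_l=[2^{-l},2^{-l}+4^{-l}].
\]
Note that $8^l\la_l^\eta=\la_l^{4/N}\le\la_l^{\eps/4}$.

\smallskip\noindent\emph{Step I. The position of the path.} Put $r_l=2^{-l(1+\eps/2)/\alpha}$ and $r'_k=2^{-k(1-\eps/2)/\alpha}$. By Lemma \ref{facts}(ii) and (iii), the events
\[
\{|L_{2^{-l}}|\le3r_l\},\qquad\Big\{\sup_{t\in I_l}|L_t-L_{2^{-l}}|>r_l\Big\},\qquad\Big\{\sup_{t\le2^{1-k}}|L_t|>r_k'/2\Big\}
\]
have summable probabilities. So almost surely, for large $l$ and $k$,
\begin{equation}\label{position}
\inf_{t\in I_l}|L_t|\ge2r_l,\qquad\sup_{t\le2^{1-k}}|L_t|\le r_k'/2 .
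\end{equation}
Fix $\omega$ for which \eqref{position}, Lemma \ref{size} and Proposition \ref{sim} hold.

\smallskip\noindent\emph{Step II. The drift.} Let $\chi_0$ be smooth, supported in the open unit ball and equal to $1$ near $0$. Define $\tilde B_l$ like $B_l$, with $\varphi_\la(x)\chi_0(\la^{1/2}x)$ in place of $\varphi_\la(x)$. We have $\la_l^{-1/2}\le r_l$. Hence, for large $l$, $\tilde B_l$ vanishes when $|x|\le r_l$ and when $|x|\ge1$.

By \eqref{kernel}, on $\{|x|\le1\}$ the difference $\tilde B_l-B_l$ and its derivatives $D$, $\partial_t$, $\partial_tD$ are $O(\la_l^{-n})$ for every $n$. We now use Lemma \ref{size}, Bernstein's inequality and interpolation. They show that the norm of $\tilde B_l$ is at most $C\la_l^{\beta+\bar\sigma+\eta}$, in $C_b^\beta$ in case (A) and in $C^{\kappa,\beta}$ in case (T). Therefore the series
\[
b=\sum_{l\ge l_0}8^l\la_l^{-1}\tilde B_l\,e_1
\]
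converges in the required space. Its sum is continuous and compactly supported. We take $l_0$ so large that all the above properties hold for $l\ge l_0$ and $\|b\|_0\le1$.

The function $X=L+ye_1$ solves \eqref{eq} with $s=0$ and $x=0$ if $y_0=0$ and
\begin{equation}\label{ode}
\dot y_t=b(t,L_t+y_te_1)\cdot e_1 .
\end{equation}

\noindent\emph{Step III. The effective equation.} Let $y$ solve \eqref{ode} on $[s,t]\subset[2^{-k},2^{1-k}]$, and suppose that $|y|\le1/\la_k$ there. We claim that $z=\la_ky$ satisfies
\begin{equation}\label{eff}
z_t-z_s=8^k\int_{[s,t]\cap I_k}g_{\la_k}(z_r)dr+o(1)\qquad(k\to\infty),
\end{equation}
uniformly in $s$, $t$ and $y$.

For large $k$ we have $|L_r+y_re_1|\le r'_k$ on $[s,t]$. Also $r_k'\le r_l$ if $l<(1-\eps)k$. So the terms of $b$ with $l<(1-\eps)k$ vanish along the solution. For $[s',t']\subset[s,t]$ we obtain
\begin{equation}\label{bands}
y_{t'}-y_{s'}=\sum_{l\ge(1-\eps)k}8^l\la_l^{-1}\int_{s'}^{t'}B_l(r,L_r+y_re_1)dr+O(\la_k^{-2}).
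\end{equation}
Extend $y$ by constants to $[0,1]$; it is $1$-Lipschitz. By \eqref{b1}, the terms with $l>(1+\eps)k$ contribute at most $C\la_k^{-(1+\eps)(1-\eps/4)}=o(1/\la_k)$.

Now let $(1-\eps)k\le l\le(1+\eps)k$. We check \eqref{slow} with $\la=\la_l$. The first condition holds because $(1+\eps)(1-\theta)\le1$. For the second, let $|t'-s'|\le\la_l^{-\theta}$. Applying \eqref{b1} to every term of \eqref{bands} gives
\[
|y_{t'}-y_{s'}|\le C\la_k^{-(1-\eps)(1-\eps/4+\theta/2)} .
\]
For large $k$ this is at most $\la_l^{-1-\theta/4}$, since $(1-\eps)(1-\eps/4+\theta/2)>(1+\eps)(1+\theta/4)$.

By Proposition \ref{sim} we may therefore replace $\int_s^tB_l(r,L_r+y_re_1)dr$ by $\int_{[s,t]\cap I_l}g_{\la_l}(\la_ly_r)dr$ for each of these $l$. The total error in \eqref{bands} is at most
\[
\sum_{l\ge(1-\eps)k}8^l\la_l^{-1-\theta/10}\le C\la_k^{-(1-\eps)(1+4\eps-\eps/4)}=o(1/\la_k).
\]
The set $[s,t]\cap I_l$ has length zero for $l\neq k$, and \eqref{eff} follows.

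\smallskip\noindent\emph{Step IV. Passing from one scale to the next.} Put $\delta_k=1/(4\la_{k+1})$. We claim that there is $k_0$ such that, for $k>k_0$, every solution of \eqref{ode} on $[2^{-k},2^{1-k}]$ satisfies
\begin{equation}\label{step}
y_{2^{-k}}\ge\delta_k\quad\Longrightarrow\quad y_{2^{1-k}}\ge\delta_{k-1}.
\end{equation}
Indeed, $z=\la_ky$ starts at or above the level $a=2^{-N-2}$. By \eqref{eff} and \eqref{g}, it can decrease by at most $o(1)$ over any interval on which $0\le z\le1$. So for large $k$ it cannot pass from $a$ down to $a/2$, nor from $1/2$ down to $1/4$. In particular $z\ge a/2$ throughout.

Suppose that $z<1/2$ on all of $I_k$. Then by \eqref{eff} it increases over $I_k$ by at least $c\,8^k4^{-k}a/2-o(1)$, which is impossible for large $k$. Hence $z\ge1/2$ at some time, and $z\ge1/4$ afterwards. This proves \eqref{step}.

\smallskip\noindent\emph{Step V. Two solutions.} For $n>k_0$, Carath\'eodory's existence theorem gives a solution $y^n$ of \eqref{ode} on $[2^{-n},1]$ with $y^n_{2^{-n}}=\delta_n$. Extend it by a constant to $[0,1]$. By \eqref{step}, $y^n_{2^{-k_0}}\ge\delta_{k_0}$.

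The functions $y^n$ are $1$-Lipschitz and $b$ is bounded and continuous. So a subsequence converges uniformly to a solution $y^+$ of \eqref{ode} with $y^+_0=0$ and $y^+_{2^{-k_0}}\ge\delta_{k_0}$. Since $g_\la$ is odd, the same argument gives a solution $y^-$ with $y^-_0=0$ and $y^-_{2^{-k_0}}\le-\delta_{k_0}$. Thus $L+y^+e_1$ and $L+y^-e_1$ are different solutions of \eqref{eq}.
\end{proof}

\end{document}
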